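# Symplectic deformations of Milnor fibrations and simultaneous resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smoothing of a normal complex surface singularity admits a simultaneous resolution after base change if and only if some non-trivial power of its monodromy can be deformed to the identity through symplectomorphisms, where the symplectic form may change arbitrarily in the interior of the Milnor fiber. In particular, the monodromy of every smoothing of a non-rational singularity has infinite order, and keeps infinite order under every symplectic deformation. This proves a conjecture of Konno, Lin, Mukherjee and Muñoz-Echániz for all isotopies that preserve some varying symplectic structure. A parallel criterion holds for degenerations of minimal surfaces with $b_1=0$. The proof extracts a deformation invariant from fixed point Floer cohomology and bounds it using the minimal model program.

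## 1. Introduction

In this article we use fixed point Floer cohomology and the birational geometry of threefolds to study the monodromy of complex surfaces. The applications concern *singularity theory* (simultaneous resolution, §1.1) and *closed symplectic 4-manifolds* (the filling problem, §1.2).

Let $(\mathcal V,p)\to(\mathbb C,0)$ be a smoothing of a normal surface singularity $(V,p)$. Its Milnor fiber is a Liouville domain $(M,\omega)$, and its monodromy is a class $\psi\in\pi_0\mathrm{Symp}(M,\omega,\partial)$ (see [Sei00]). A *simultaneous resolution* is a proper modification of $\mathcal V$ that is smooth over the base and does not change the nearby fibers. By Brieskorn [Bri68], smoothings of ADE singularities have one after a base change $t\mapsto t^k$, and so $\psi^k$ is smoothly isotopic to the identity. If the geometric genus $p_g(V)$ is positive, there is never one [KLMM24a, §2.2]. Konno, Lin, Mukherjee and Muñoz-Echániz conjectured that the monodromy accounts for this failure:

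**Conjecture 1** ([KLMM24a, §1.1 and §2.2]). *If $p_g(V)>0$ and the link is a rational homology sphere, then $\psi$ has infinite order in $\pi_0\mathrm{Diff}(M,\partial)$.*

Brieskorn's isotopy cannot be made symplectic for the fixed form $\omega$ [Sei00]. It does become symplectic once the form is allowed to move. This suggests the following notion.

**Definition 1.1.** Let $(M,\omega)$ be a compact symplectic 4-manifold, possibly closed, and let $f\in\mathrm{Symp}(M,\omega,\partial)$. A *deformation* of $f$ is a smooth path of pairs $(\omega_s,f_s)$, $s\in[0,1]$, starting at $(\omega,f)$, where $\omega_s$ is a symplectic form equal to $\omega$ near $\partial M$ and $f_s\in\mathrm{Symp}(M,\omega_s,\partial)$. We call $f$ *deformation trivial* if it has a deformation with $f_1=\mathrm{id}$.

The deformation need not be small, and the class $[\omega_s]$ may vary freely. Thus $f$ is deformation trivial when it has a smooth isotopy to the identity that preserves a path of symplectic forms. Fragile symplectomorphisms, in the sense of [Sei08, KLMM24a], are deformation trivial. So are all products of squared Dehn–Seidel twists and their inverses: by [Sei08, §1] it suffices to move $[\omega]$ slightly in a direction that pairs non-trivially with each of the spheres.

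Our main result is the following.

**Theorem A.** *For any smoothing of any normal surface singularity, the following are equivalent:*

1. *the smoothing admits a simultaneous resolution after a finite base change;*
2. *$\psi^k$ is deformation trivial for some $k\neq0$.*

*When these hold, an arbitrarily small deformation suffices in (2).*

The singularity need not be quasi-homogeneous or Gorenstein, and there is no condition on its link or its genus. The triple $(M,\omega,\psi)$ is defined only up to Liouville homotopy. This does not affect (2), since a compactly supported deformation in the completion of $M$ can be moved into $M$ by the Liouville flow.

### 1.1. Monodromy of surface singularities

**Corollary 1.2.** *If $p_g(V)>0$, then for every smoothing and every deformation $(\omega_s,\psi_s)$ of its monodromy, each $\psi_s$ has infinite order in $\pi_0\mathrm{Symp}(M,\omega_s,\partial)$. No non-trivial power of $\psi$ is fragile or a product of squared Dehn–Seidel twists. Among isolated hypersurface singularities in $\mathbb C^3$, the ADE singularities are exactly those for which a non-trivial power of $\psi$ is deformation trivial.*

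We do not prove Conjecture 1 itself. Corollary 1.2 proves it for isotopies that preserve a path of symplectic forms, and says nothing about other isotopies.

Theorem A also has a group-theoretic consequence. For a hypersurface singularity, let $G$ be the fundamental group of the complement of the discriminant in the semi-universal base, modulo the squares of the meridians. For ADE singularities, $G$ is the Weyl group. Meridians act by Dehn–Seidel twists, so we obtain:

**Corollary 1.3.** *For every isolated hypersurface singularity in $\mathbb C^3$ that is not ADE, the loop defining the Milnor fibration has infinite order in $G$. If $\psi$ acts with finite order on $H_2(M)$, then $G\to\mathrm{Aut}\,H_2(M)$ has infinite kernel.*

For the fixed exact form, the order of $\psi$ has been studied by Seidel [Sei00], McLean [McL19] and, for Wahl singularities, Buck [Buc25]. Such results give infinite order already for the $A_1$ singularity, so they do not detect simultaneous resolutions. In the smooth category, Conjecture 1 is proved in [KLMM24a] for equivariant smoothings of quasi-homogeneous minimally elliptic singularities. The sequel [KLMM24b] states it for equivariant smoothings of all non-rational quasi-homogeneous singularities. Both papers rely on the circle action on the link.

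**Remark 1.4.** The argument of [KLMM24b] uses a statement of [KPT24, §3]: if a boundary Dehn twist is trivial, then the $\mathbb Z/p$-action on the boundary extends to a homotopy coherent action on the filling, with trivial monodromy. As stated in that preprint, this seems to need a further hypothesis. The Hopf action on the boundary of a punctured $T^4$ has trivial twist. An extension would give a $T^4$-bundle over $B\mathbb Z/p$ with trivial monodromy and a section with non-zero normal Euler class. But the fiberwise universal cover would have contractible fibers and two disjoint sections, which forces that class to vanish. We use neither [KPT24] nor [KLMM24b].

### 1.2. Degenerations of closed surfaces

Let $\mathcal X\subset\mathbb P^N\times\Delta$ be a flat family over a disc, with smooth connected surfaces as fibers over $\Delta^*=\Delta\setminus0$. The Fubini–Study form gives a monodromy $\phi\in\pi_0\mathrm{Symp}(X,\omega)$. We say that the family *can be filled in* if, after a finite base change, it is bimeromorphic to a smooth proper family by a map that is an isomorphism over $\Delta^*$. Friedman [Fri83] showed that the action of $\phi$ on cohomology does not decide this.

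**Theorem B.** *Suppose that $K_X$ is nef and $b_1(X)=0$. Then the family can be filled in if and only if $\phi^k$ is deformation trivial for some $k\ne0$.*

Theorem B applies to any polarisation, and to Enriques and elliptic surfaces as well as surfaces of general type. Mod 2 obstructions to smooth fillings were found by Konno–Lin–Mukherjee–Muñoz-Echániz [KLMM25] and You–Zhang [YZ26]. Those obstructions disappear after a further base change.

**Corollary 1.5.** *Every smooth surface of degree $d\geq5$ in $\mathbb P^3$ has a symplectomorphism that acts trivially on cohomology and keeps infinite order under every deformation.*

By Moser's argument, such a symplectomorphism deforms along every small change of $\omega$. So the symplectic Torelli group is infinite for all forms near $\omega$, including the generic ones, which have no Lagrangian spheres.

### 1.3. Outline and comments

§2 recalls fixed point Floer cohomology $HF$ and its action of $H^*(X)$. We consider the dimension $g$ of $HF/H^{>0}(X)\cdot HF$, which is at most $1$ for the identity. Seidel used this module structure to detect mapping classes of Riemann surfaces [Sei02].

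§3 shows that the value of $g$ at generic cohomology classes is invariant under arbitrary deformations. The energy estimate is that of Lê–Ono [LO95]; compare [Ono06, Rit10].

§4 and §5 show that $g\geq2$ whenever a degeneration has two reduced components of discrepancy less than $1$ over a minimal model. The link between indices of fixed points and discrepancies is due to McLean [McL19]; see also Fernández de Bobadilla–Pełka [FP24]. We use a different model for the monodromy, which allows closed fibers and any taming form. The cocycles we construct are analogues of the classes of Ganatra–Pomerleano [GP21]; see also Bai–Haney [BH26].

§6 shows that two such components exist unless the family can be filled in, and deduces the theorems.

## 2. Mapping tori and Floer cohomology

### 2.1. Mapping tori

Let $P\to S^1=\mathbb R/2\pi\mathbb Z$ be a smooth bundle whose fiber $X$ is a closed connected 4-manifold, and let $\theta$ be the coordinate on the base. Write $\mathcal S(P)$ for the space of closed 2-forms on $P$ that are symplectic on the fibers.

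Each $\Omega\in\mathcal S(P)$ determines a vector field $R$ with $\iota_R\Omega=0$ and $d\theta(R)=1$. The time $2\pi$ flow of $R$ is the monodromy, and an *orbit* is a closed trajectory of period $2\pi$. Deformations of the monodromy correspond to paths in $\mathcal S(P)$. If a path has constant cohomology class, Moser's argument identifies its endpoints up to adding a form $d(H\,d\theta)$.

### 2.2. Floer cohomology

Let $\Lambda_0$ be the ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in\mathbb F_2$ and $0\le\lambda_i\to\infty$, and let $\Lambda$ be its fraction field. Suppose the orbits are non-degenerate, and choose a generic $\Omega$-tame almost complex structure $J$ on the vertical tangent bundle.

A *trajectory* from $x$ to $y$ is a map $u:\mathbb R\times S^1\to P$ covering the projection to $S^1$, converging to $x$ as $s\to-\infty$ and to $y$ as $s\to+\infty$, and solving
$$\partial_su+J(\partial_\theta u-R)=0 .$$
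Its energy is $E(u)=\int u^*\Omega\geq0$.

The complex $CF$ is the free $\Lambda_0$-module on the orbits. The coefficient of $y$ in $dx$ counts trajectories of index $1$, modulo translation, with weight $T^{E(u)}$. A class $\alpha\in H^k(X;\mathbb F_2)$ acts by counting, with the same weights, trajectories of index $k$ for which $u(0,0)$ lies on a generic cycle dual to $\alpha$.

Symplectic 4-manifolds are semipositive, so the classical construction applies [DS94, HS95, PSS96, Sei97, MS12]. We use two of its standard properties.

* **(F1)** If $B>\int_{S^1}(\max H-\min H)\,d\theta$, there are continuation maps in both directions between $HF(P,\Omega;\Lambda_0)$ and $HF(P,\Omega+d(H\,d\theta);\Lambda_0)$. They commute with the action of $H^*(X)$, and both composites equal $T^B$.
* **(F2)** If the monodromy is the identity, then $HF(P,\Omega;\Lambda)$ is the quantum cohomology of $X$, with $H^*(X)$ acting by the quantum product.

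By (F1), $HF(P,\Omega;\Lambda)$ is defined for every $\Omega\in\mathcal S(P)$, and it is unchanged along paths of constant class.

**Definition 2.1.** Set $g(P,\Omega)=\dim_\Lambda\big(HF/H^{>0}\cdot HF\big)$. Here $HF=HF(P,\Omega;\Lambda)$, and $H^{>0}\cdot HF$ is the span of the images of all classes of positive degree.

In the situation of (F2) we have $g\le1$, because $\alpha*1=\alpha$.

**Lemma 2.2.** *Suppose the orbits are non-degenerate and $g(P,\Omega)\leq1$. Then there are $B_0\ge0$ and $v\in HF(\Lambda_0)$ with*
$$T^{B_0}HF(\Lambda_0)\subset\Lambda_0v+H^{>0}\cdot HF(\Lambda_0).$$

*Proof.* Since $\Lambda_0$ is a valuation ring, $\ker d$ is a direct summand of $CF$. Hence $HF(\Lambda_0)$ is finitely generated. Choose $v$ spanning the quotient in Definition 2.1. Each generator is then carried into the right-hand side by some power of $T$. ∎

## 3. Invariance under deformations

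Fix a linear subspace $W\subset H^2(P;\mathbb R)$, and let $\mathcal S_W\subset\mathcal S(P)$ consist of the forms with class in $W$. Call $\Omega\in\mathcal S_W$ *generic* if every element of $H_2(P;\mathbb Z)$ annihilated by $[\Omega]$ is annihilated by $W$. The non-generic classes lie in countably many hyperplanes of $W$, so generic forms are dense.

**Proposition 3.1.** *The function $g$ takes a single value on the generic forms in each path component of $\mathcal S_W$.*

*Proof.* By density, it suffices to prove this in a neighbourhood of an arbitrary $\Omega\in\mathcal S_W$. After adding a fixed form $d(H\,d\theta)$, we may assume that the orbits of $\Omega$ are non-degenerate.

Let $U$ be an open tubular neighbourhood of the orbits. Since $H^2(U)=0$, a basis of $W$ is represented by closed forms $\beta_i$ that vanish on $U$. Set $\Omega_b=\Omega+\sum b_i\beta_i$, with vector field $R_b$. Any form of $\mathcal S_W$ near $\Omega$ is joined by a linear path to a cohomologous $\Omega_b$. So it is enough to consider the forms $\Omega_b$ with $|b|\le\varepsilon$.

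*Step 1: an energy estimate.* There is $\delta>0$ such that every section $\gamma$ of $P$ not contained in $U$ satisfies $\|\dot\gamma-R\|_{L^2}\geq\delta$. Otherwise Arzelà–Ascoli would produce an orbit not contained in $U$. In particular, $R_b$ has the same orbits as $R$ when $\varepsilon$ is small.

Consider the Floer equation with $s$-dependent data $(R_s,J_s)$, where $J_s$ is close to $J$, $R_s=R$ on $U$, and $|R_s-R|=O(\varepsilon)$. For a solution $u$, put $\xi=\partial_su$. Then
$$\int_{S^1}\Omega_b(\partial_su,\partial_\theta u)\,d\theta=\int_{S^1}\Omega_b(\xi,J_s\xi)\,d\theta+\int_{S^1}\Omega_b(\xi,R_s-R_b)\,d\theta .$$
The last integral vanishes if the loop $u(s,\cdot)$ lies in $U$. If it does not, that integral is $O(\varepsilon)\|\xi\|_{L^2}$, while $\|\xi\|_{L^2}$ is bounded below by a fixed multiple of $\delta$. So for small $\varepsilon$ there is $c>0$ with
$$\int u^*\Omega_b\ \geq\ c\int|\partial_su|^2\qquad\text{for all }|b|\le\varepsilon. \tag{3.1}$$

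*Step 2: fixing the trajectories.* By (3.1) and Gromov–Floer compactness, counting the trajectories of $(R,J)$ with weights $T^{\int u^*\Omega_b}$ defines a complex $C_b$, together with its operators $\alpha$. The same estimate applies to the continuation equations between $R$ and $R_b$ and to the usual homotopies between them. Hence $H(C_b)\cong HF(P,\Omega_b)$, compatibly with the action of $H^*(X)$.

*Step 3: generic weights.* The complex $C_b$ splits according to the classes of the orbits in $H_1(P;\mathbb Z)$. In each summand, join every orbit to a base orbit by a 2-chain, and rescale the generators by the $\Omega_b$-areas of these chains. Each trajectory $u$ then determines a class $[u]$ in $\Pi=H_2(P;\mathbb Z)/W^\perp$, and its weight is $T^{\Omega_b([u])}$.

Let $\mathcal R$ be the ring of formal sums $\sum_{A\in\Pi}n_Ae^A$ over $\mathbb F_2$ such that, for each $|b|\le\varepsilon$, only finitely many terms have $\Omega_b(A)$ below any given bound. The differential and the operators $\alpha$ on $C_b$ are obtained from fixed matrices over $\mathcal R$ through the homomorphism
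$$\mathcal R\to\Lambda,\qquad e^A\mapsto T^{\Omega_b(A)}.$$
If $\Omega_b$ is generic, it is injective on $\Pi$, so this homomorphism is injective. Then $\mathcal R$ is a domain and $\Lambda$ is an extension of its fraction field. Thus $g(P,\Omega_b)$ can be computed over that fraction field, and it does not depend on the generic $b$. ∎

## 4. The monodromy of a normal crossings degeneration

Let $f:\mathcal Y\to\Delta$ be a projective morphism with connected fibers from a complex 3-manifold. Assume that $f$ is a submersion over $\Delta^*$ and that $Y_0=f^{-1}(0)=\sum m_iE_i$ has simple normal crossings. We shrink $\Delta$ freely, so that $\mathcal Y$ retracts onto $Y_0$ and all data extend over a larger disc. Write $I$ for the complex structure, $|\cdot|$ for a fixed Hermitian metric, and $P_r=f^{-1}\{|t|=r\}$. A 2-form is *taming* if $\Omega(v,Iv)>0$ for all $v\ne0$.

**Theorem 4.1.** *Suppose that $K_{\mathcal Y}=N+\sum c_iE_i$ in $H^2(\mathcal Y;\mathbb Q)$, where $N$ is nef on $Y_0$ and all $c_i\geq0$. Suppose that two components $E_1,E_2$ satisfy $m_j=1$ and $c_j<1$. Then $g(P_r,\Omega)\geq2$ for every closed taming form $\Omega$ on $\mathcal Y$.*

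The proof occupies this section and the next.

### 4.1. A conical form

Let $\rho_i\le1$ be the norm of the canonical section of $\mathcal O(E_i)$ for some Hermitian metric. Put $a_i=d\log\rho_i$ and $b_i=-a_i\circ I$. If $z_i$ is a local equation of $E_i$, then $a_i-d\log|z_i|$ and $b_i-d\arg z_i$ are smooth. In particular, $db_i$ extends smoothly over $\mathcal Y$.

For a small fixed $\epsilon>0$, define on $\mathcal Y\setminus Y_0$
$$\Omega^c=\Omega+\epsilon\sum_id(\rho_ib_i)=\Omega+\epsilon\sum_i\rho_i\,db_i+\epsilon\sum_i\rho_i\,a_i\wedge b_i .$$
Then $\Omega^c(v,Iv)$ is uniformly comparable to
$$|v|_c^2=|v|^2+\sum_i\rho_i\big(a_i(v)^2+b_i(v)^2\big),$$
and $|\Omega^c(v,v')|\lesssim|v|_c|v'|_c$. The linear path from $\Omega$ to $\Omega^c$ shows that $g(P_r,\Omega^c)=g(P_r,\Omega)$.

We also need a smooth version. Let $h$ be smooth and non-decreasing, with $h=0$ near $0$, $h(\rho)\le\rho$, and $h(\rho)=\rho$ outside a small interval. Choosing this interval small enough, the form
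$$\Omega_r=\Omega+\epsilon\sum_i d(h(\rho_i)b_i)$$
equals $\Omega^c$ over $|t|\geq e^{-2}r$. It is smooth on $\mathcal Y$ and cohomologous to $\Omega$. Since $h'\ge0$, it satisfies $\Omega_r(v,Iv)\geq c|v|^2$ with $c>0$ independent of $r$.

Let $\theta=\arg f$, and let $R$ be the vector field of $\Omega^c|_{P_r}$. Define $\kappa>0$ by $\iota_R\Omega^c=-\kappa\,d\log|f|$. A *good chart* is a polydisc with coordinates $(w,t)\in\mathbb C^2\times\mathbb C$ in which $f=t$, and whose closure meets only one component of $Y_0$.

**Lemma 4.2.** *There are $\gamma>0$ and finitely many good charts such that, for small $r$:*

1. *$\kappa\lesssim r^\gamma$ and $|R|\lesssim r^\gamma$ on $P_r$;*
2. *every orbit lies in one of these charts;*
3. *in any good chart, with $t=re^{s+i\theta}$ and $-2\le s\le0$, the form $\Omega^c$ converges in $C^\infty$, as $r\to0$, to a taming form on the $w$-polydisc.*

*Proof.* Near a point of $Y_0$, choose coordinates with $f=\prod_{l\le k}z_l^{m_l}$, numbering the components through the point by $1,\dots,k$. Put $\theta_l=\arg z_l$. Define a vector field $Z$ by $\iota_Z\Omega^c=-d\log|f|$, so that $\kappa=1/d\theta(Z)$ and $R=\kappa Z$. We compare $Z$ with
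$$Z_0=\sum_{l\le k}\frac{m_l}{\epsilon\rho_l}\,\partial_{\theta_l}.$$

Since $|\partial_{\theta_l}|\lesssim\rho_l$, we have $|Z_0|\lesssim1$. Also $a_l(Z_0)=O(1)$ and $b_l(Z_0)=m_l/(\epsilon\rho_l)+O(1)$. Therefore
$$\iota_{Z_0}\Omega^c=-\sum_{l\le k} m_la_l+\sum_{l\le k}\big(O(\rho_l)a_l+O(\rho_l)b_l\big)+O(1).$$
The form $d\log|f|-\sum m_la_l$ is smooth. So $\iota_{Z-Z_0}\Omega^c$ is bounded in the norm dual to $|\cdot|_c$, and hence $|Z-Z_0|_c\lesssim1$. It follows that $|Z|\lesssim1$ and
$$d\theta_l(Z)=\frac{m_l}{\epsilon\rho_l}+O(\rho_l^{-1/2}).$$

After shrinking the chart, $d\theta_l(Z)\geq m_l/(2\epsilon\rho_l)>0$ for all $l\le k$. Since $d\theta=\sum m_l\,d\theta_l$, we get $\kappa\lesssim\min_l\rho_l\lesssim r^{1/\sum m_l}$. Covering $Y_0$ by finitely many such charts proves (1).

By (1), orbits are short when $r$ is small, so each lies in a single chart. Along an orbit, each $\theta_l$ increases by a positive multiple of $2\pi$, while $\sum m_l\theta_l$ increases by exactly $2\pi$. This forces $k=1$ and $m_1=1$, which proves (2).

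In a good chart meeting $E_i$, the form $\rho_ib_i$ and all its derivatives in $(w,s,\theta)$ are $O(r)$. The remaining terms of $\Omega^c$ are smooth and converge to their restrictions to $E_i$. This proves (3). ∎

Radial parallel transport identifies $(P_r,\Omega^c)$ with $(P_{r_0},\Omega^c+d(G\,d\theta))$, where $G$ is minus the integral of $\kappa\,d\log|f|$ along the transport. By Lemma 4.2(1),
$$\sup|G|\ \text{ is bounded independently of }r\le r_0. \tag{4.1}$$

### 4.2. Orbits and their indices

For $j=1,2$, choose disjoint good charts centred on $E_j$ and containing the balls $\{|w|\le3\}$. Let $q\geq0$ be a function that equals $|w|^2$ on $\{|w|\le1\}$ in each of the two charts, and is a positive constant outside the two balls $\{|w|\le2\}$. Fix a small $\lambda>0$, and then take $r$ small. We work on $P_r$ with
$$\Omega^H=\Omega^c+d(H\,d\theta),\qquad H=\lambda q+H'.$$
Here $H'\geq0$ is a much smaller perturbation. It vanishes on the two unit balls and makes all orbits non-degenerate. From now on, orbits and trajectories are those of $\Omega^H$, with vector field $R^H$ and with $J$ close to $I$.

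By Lemma 4.2, the following hold.

* The quantity $\sup|R^H|$ is as small as we like.
* Every orbit $x$ lies in a good chart, meeting a component $E_{i(x)}$ of multiplicity one. In the $w$-coordinates, the linearised flow along $x$ stays close to the identity.
* The unit ball of the $j$th chart contains exactly one orbit $x_j$, which converges to $w=0$ as $r\to0$.

Let $D_x\subset\mathcal Y$ be a small disc bounding $x$ in its chart. It satisfies $D_x\cdot E_l=\delta_{l,i(x)}$. Put $c(x)=c_{i(x)}$.

Let $\mu(x)$ be the Conley–Zehnder index in the $w$-coordinates. We normalise it so that a critical point of a $C^2$-small function $H$ has $\mu$ equal to its Morse index. A non-degenerate path of symplectic matrices near the identity is homotopic to the flow of a small quadratic Hamiltonian. Hence $0\le\mu(x)\le4$ for all $x$. Also $\mu(x_j)=0$.

A trajectory $u$ from $x$ to $y$ defines a class $A(u)=[D_x+u-D_y]\in H_2(\mathcal Y;\mathbb Z)$, and
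$$\operatorname{ind}u=\mu(y)-\mu(x)-2K_{\mathcal Y}\cdot A(u). \tag{4.2}$$
Since $u$ avoids $Y_0$, we have $\sum_l c_lE_l\cdot A(u)=c(x)-c(y)$. So (4.2) becomes
$$\mu(y)+2c(y)=\mu(x)+2c(x)+\operatorname{ind}u+2N\cdot A(u). \tag{4.3}$$
By Stokes' theorem, for small $\lambda$ and $r$,
$$\big|E(u)-[\Omega]\cdot A(u)\big|\le1. \tag{4.4}$$

### 4.3. Positivity of trajectories

**Lemma 4.3.** *Let $\Theta$ be a closed taming form on a neighbourhood of $Y_0$. If $r$ and $\varrho=\sup|R^H|$ are small enough and $J$ is close enough to $I$, then $[\Theta]\cdot A(u)\geq0$ for every trajectory $u$.*

*Proof.* Taming is an open condition. So $[\Theta]$ is a convex combination of finitely many rational classes with taming representatives, and we may assume that $[\Theta]$ is integral.

Put $\xi=\partial_su$ and $e(s)=\|\xi(s,\cdot)\|_{L^2}$. Since $\partial_\theta u=R^H+J\xi$, there are constants $c,C>0$ with
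$$\int_{S^1}\Theta(\partial_su,\partial_\theta u)\,d\theta\geq c\,e(s)^2-C\varrho\,e(s).$$
This is non-negative outside the closed set $S=\{s:e(s)\le C\varrho/c\}$. The set $S$ contains all $s$ with $|s|$ large.

For $s\in S$, the loop $u(s,\cdot)$ has length $O(\varrho)$. It therefore bounds a disc $D_s$ of area $O(\varrho^2)$ in a small ball of $\mathcal Y$. The integer
$$n(s)=[\Theta]\cdot\big[D_x+u|_{(-\infty,s]\times S^1}-D_s\big]$$
is locally constant on $S$. It equals $0$ for $s\ll0$ and $[\Theta]\cdot A(u)$ for $s\gg0$.

Across a component of $\mathbb R\setminus S$, the change in $n$ is at least $-O(\varrho^2)$. For small $\varrho$ this exceeds $-1$, so the change is non-negative. There are finitely many jumps, and the lemma follows. ∎

**Lemma 4.4.** *Given $L>0$, the following holds when $\lambda$ and $r$ are small enough and $J$ is close enough to $I$. No trajectory of positive index and energy at most $L$ ends at $x_1$ or $x_2$.*

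*Proof.* Choose an integer $n>0$ with $nN$ integral, and put $\eta=1/(2n(L+1))$. The class $N+\eta[\Omega]$ has a taming representative near $Y_0$. Indeed, let $\mathcal L$ be relatively ample and $\delta>0$ small. Then $[\Omega]-\delta c_1(\mathcal L)$ has a taming representative, and $N+\eta\delta c_1(\mathcal L)$ is a Kähler class near $Y_0$.

If $E(u)\le L$, Lemma 4.3 and (4.4) give $N\cdot A(u)\geq-\eta(L+1)>-1/n$. Hence $N\cdot A(u)\geq0$.

Now suppose that $u$ runs from $x$ to $x_j$ and has positive index. By (4.3),
$$2>2c_j\geq\mu(x)+2c(x)+\operatorname{ind}u .$$
Since $\mu(x)$ and $c(x)$ are non-negative, this forces $\operatorname{ind}u=1$ and $\mu(x)=0$. But then (4.2) shows that $\operatorname{ind}u$ is even, a contradiction. ∎

## 5. Cocycles from the central fiber

### 5.1. A filling with a cylindrical end

Choose a smooth non-decreasing function $\sigma$ with $\sigma(s)=s$ for $s\le-1$ and $\sigma(s)=0$ for $s\geq0$. Let $\widehat{\mathcal Y}\to\mathbb C$ be the pullback of $\mathcal Y\to\Delta$ by the map $e^{s+i\theta}\mapsto re^{\sigma(s)+i\theta}$. Over $s\le-1$ it is an open subset of $\mathcal Y$, and over $s\geq0$ it is $[0,\infty)\times P_r$.

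Let $\chi(s)$ be non-decreasing, equal to $0$ for $s\le0$ and to $1$ for $s\geq1$. Let $F(s)$ vanish for $s\le-2$, be positive for $s>-2$, and have very small integral. Put
$$\widehat\Omega=\Omega_r+d(\chi H\,d\theta)+F\,ds\wedge d\theta .$$
Since $\kappa>0$ and $\chi'H\geq0$, this form is positive on horizontal planes over $s\geq-2$. So it is symplectic.

We define an $\widehat\Omega$-tame almost complex structure $\widehat J_0$ that equals $I$ on the fibers and makes the projection holomorphic.

* Over $s\le-2$, it is $I$.
* Over $s\geq-1$, it preserves the $\widehat\Omega$-horizontal distribution.
* In between, we interpolate linearly. The tame structures with prescribed vertical part and holomorphic projection form a convex set, so this is allowed.

Let $\widehat J$ be a generic small perturbation of $\widehat J_0$ that agrees over $s\geq1$ with the cylindrical structure defined by $(R^H,J)$. We do not require the projection to be $\widehat J$-holomorphic over $s<1$.

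A *plane* is an unparametrised $\widehat J$-holomorphic map $\mathbb C\to\widehat{\mathcal Y}$ of degree one over the base, asymptotic to an orbit. Over $s\geq1$ it is the graph of a solution of the Floer equation. Its area $\mathcal A(u)=\int u^*\widehat\Omega$ is positive, and its intersection numbers $u\cdot E_l$ are defined. Planes are somewhere injective, hence regular for generic $\widehat J$.

For $i=1,2$, define
$$S_i=\sum_x\sum_uT^{\mathcal A(u)}x\ \in CF(P_r,\Omega^H).$$
Here $u$ runs over the planes of index $0$ asymptotic to $x$ with $u\cdot E_l=\delta_{il}$ for all $l$.

The usual compactness argument [BEHWZ03, MS12] shows that $S_i$ is well defined and closed. To see this, note that a symplectic 6-manifold is semipositive. For generic $\widehat J$, simple spheres have $c_1\geq0$. Those with $c_1=0$ are isolated and miss all planes of index at most $1$. For generic $J$, the fibers of the cylindrical end contain only spheres with $c_1\geq1$. So sphere bubbling does not occur in moduli spaces of dimension at most $1$.

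The ends of the 1-dimensional moduli spaces are therefore pairs consisting of a plane and a trajectory. Attaching a trajectory $u'$ adds $E(u')$ to the area and does not change the intersection numbers with the $E_l$. Hence $dS_i=0$.

**Lemma 5.1.** *For fixed $\lambda$ there is $a_0\in(0,\frac12)$ with the following property. Suppose that $r$ and $\int F$ are small and that $\widehat J$ is close enough to $\widehat J_0$. Then exactly one plane asymptotic to $x_j$ has area at most $a_0$. It has index $0$ and lies in the class of $D_{x_j}$, and its area tends to $0$ with $r$ and $\int F$.*

*Proof.* By compactness and the implicit function theorem, it suffices to prove the statement for $\widehat J_0$, allowing nodal and broken curves, and to show that the unique curve is regular.

A $\widehat J_0$-holomorphic sphere lies in a fiber, so it is a holomorphic curve in $\mathcal Y$. Its area is bounded below independently of $r$. For small $a_0$ there are thus no spheres, and we are dealing with a section, possibly followed by trajectories.

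In the $j$th chart a section is given by a function $w$. By Lemma 4.2(3), its equation converges as $r\to0$ to
$$\partial_sw+i\big(\partial_\theta w-\chi(s)X_{\lambda q}(w)\big)=0,\qquad w:\mathbb C\to\mathbb C^2. \tag{5.1}$$
Here $X_{\lambda q}$ is the Hamiltonian vector field for the limiting form $\omega_j$. The energy of the part of the curve in the chart is at most $Ca_0+o(1)$.

If $a_0$ is small, the mean value inequality makes $\partial_sw$ uniformly small while the curve remains in the unit ball. The only periodic orbit of $X_{\lambda q}$ in that ball is $w=0$. So over $s\geq1$, each loop of the curve in the ball is close to $w=0$. Starting from $x_j$ at $s=+\infty$ and arguing by continuity, the whole end stays near $w=0$. Over the compact region $s\le1$, the small derivative bounds the oscillation of $w$. Thus the whole curve lies in the unit ball.

In the ball the forms are exact and $x_j$ is the only orbit, so every trajectory there is constant. For a solution of (5.1) in the ball that converges to $0$, Stokes' theorem gives
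$$\int\omega_j(\partial_sw,i\partial_sw)\,ds\,d\theta+\int\chi'(s)\,\lambda q(w)\,ds\,d\theta=2\pi\lambda q(0)=0 .$$
Both terms are non-negative, so $w\equiv0$.

The same identity for the linearised equation, with $q=|w|^2$, shows that its kernel vanishes. Its index is $\mu(x_j)=0$, so the solution $w\equiv0$ is regular. Compactness and the implicit function theorem now give exactly one solution for small $r$. It is regular, and it converges to $w\equiv0$. The statements about its class and area follow. ∎

### 5.2. Proof of Theorem 4.1

Suppose that $g\le1$. Apply Lemma 2.2 to a non-degenerate perturbation of $(P_{r_0},\Omega^c)$, for a fixed radius $r_0$. By (4.1) and (F1), there is a constant $B$, independent of $r\le r_0$ and of $H$ with $0\le H\le1$, such that $HF=HF(P_r,\Omega^H;\Lambda_0)$ contains an element $v$ with
$$T^BHF\subset\Lambda_0v+H^{>0}\cdot HF. \tag{5.2}$$

Put $L=2B+2$. Choose $\lambda$ small enough for Lemma 4.4. Then choose $r$ and the remaining data so that both Lemma 4.4 and Lemma 5.1 apply.

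Let $\ell_j:CF\to\Lambda_0/(T^L)$ take a cochain to the coefficient of $x_j$. By Lemma 4.4, $\ell_j$ vanishes on the image of $d$ and on the image of every $\alpha$ of positive degree. So $\ell_j$ descends to $HF$ and kills $H^{>0}\cdot HF$.

By (5.2) there are $k_1,k_2\in\Lambda_0$ with $T^B\ell_j(S_i)=k_i\,\ell_j(v)$. Hence
$$T^{2B}\det\big(\ell_j(S_i)\big)=0\quad\text{in }\Lambda_0/(T^L).$$

On the other hand, Lemma 5.1 shows that each $\ell_j(S_j)$ has leading term $T^{a_j}$ with $a_j<a_0$. It also shows that the off-diagonal entries are divisible by $T^{a_0}$. So the determinant has leading exponent $a_1+a_2<1$. Since $2B+1<L$, this is a contradiction. ∎

## 6. Proofs of Theorems A and B

### 6.1. Minimal models

By a *semistable minimal model* we mean a flat projective family $\mathcal X\to\Delta$ of connected surfaces, smooth over $\Delta^*$, such that $\mathcal X$ is terminal, $X_0$ is reduced, the pair $(\mathcal X,X_0)$ is dlt, and $K_{\mathcal X}$ is nef on the fibers. We use the following results.

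* After a base change, a projective degeneration has a semistable resolution [KKMS73]. The minimal model program for a semistable family of surfaces, over the disc or over another projective model, terminates. It preserves terminality, reducedness of the central fiber and the dlt condition [Kaw88; KM98, Ch. 7; Fuj22].
* Over a terminal threefold point of index $n>1$ there is a divisor of discrepancy $1/n$ [Kaw93].
* If $\mathcal Y\to\Delta$ is projective and $\mathcal Y$ is smooth, then every monodromy-invariant class in $H^2(X;\mathbb R)$ extends to $\mathcal Y$ [GN90].

**Lemma 6.1.** *Let $\mathcal X$ be a semistable minimal model. Then one of the following holds:*

1. *$X_0$ is irreducible and has only ADE singularities;*
2. *there is a resolution $\pi:\mathcal Y\to\mathcal X$ that satisfies the hypotheses of Theorem 4.1 and is an isomorphism wherever $\mathcal X\to\Delta$ is smooth.*

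*Proof.* For any log resolution $\pi$, put $N=\pi^*K_{\mathcal X}$. The coefficients $c_i$ are then discrepancies, and they are non-negative because $\mathcal X$ is terminal. The strict transform of each component of $X_0$ has $m=1$ and $c=0$. This settles the case where $X_0$ is reducible.

If $X_0$ is irreducible, the pair is plt, and $X_0$ is normal and klt by adjunction [KM98, 5.50–5.51]. If $\mathcal X$ is Gorenstein, then so is $X_0$, and its singularities are ADE.

Otherwise, some point of $X_0$ has index $n>1$ on $\mathcal X$. Let $E$ be a divisor over this point with discrepancy $1/n$, and let $m\geq1$ be the multiplicity of $X_0$ along $E$. The pair $(\mathcal X,X_0)$ is log canonical, so $1/n-m\geq-1$. Hence $m=1$. Choose $\mathcal Y$ so that $E$ appears on it. Then $E$ and the strict transform of $X_0$ are the two required components. ∎

**Proposition 6.2.** *Let $\mathcal X$ be a semistable minimal model, and let $P$ be its restriction to a small circle. Suppose we are given a bundle isomorphism $P\cong X\times S^1$, and put $W=H^2(X;\mathbb R)\subset H^2(P;\mathbb R)$. Assume that:*

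1. *for every resolution $\mathcal Y\to\mathcal X$ that is an isomorphism wherever $\mathcal X\to\Delta$ is smooth, the image of $H^2(\mathcal Y;\mathbb R)$ in $H^2(P;\mathbb R)$ lies in $W$;*
2. *some form in $\mathcal S_W$ that tames the fibers is joined in $\mathcal S_W$ to a form pulled back from $X$.*

*Then $X_0$ is irreducible and has only ADE singularities.*

*Proof.* Suppose not, and let $\mathcal Y$ be as in Lemma 6.1(2). The monodromy acts trivially on cohomology. By (1) and the invariant cycle theorem, the image of $H^2(\mathcal Y;\mathbb R)$ is exactly $W$. We can therefore perturb a Kähler form on $\mathcal Y$ to a closed taming form $\Omega$ whose restriction to $P$ is generic in $\mathcal S_W$. Theorem 4.1 gives $g(P,\Omega)\geq2$.

The forms in $\mathcal S_W$ that tame the fibers form a convex set. By (2), $\Omega$ is therefore joined in $\mathcal S_W$ to a form pulled back from $X$, and we may perturb that form on $X$ to be generic. Its monodromy is the identity, so it has $g\le1$ by (F2). This contradicts Proposition 3.1. ∎

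### 6.2. Proof of Theorem B

Suppose that the family can be filled in, and perform the base change. The smooth central fiber has even first Betti number, so it is Kähler. Extend a Kähler form on it to a closed form on the total space, using a smooth trivialisation. This form tames the nearby fibers. Its monodromy is symplectically isotopic to the identity, because the family extends over the disc. The linear path from the Fubini–Study form to this form consists of forms that tame the fibers. So the relevant power of $\phi$ is deformation trivial.

Conversely, suppose that $\phi^k$ is deformation trivial. We may take $k>0$, and the same then holds for all multiples of $k$. After a base change, we may assume that $\phi$ is deformation trivial and that the family is semistable. Since $K_X$ is nef, the minimal model program over $\Delta$ changes only the central fiber. It ends with a semistable minimal model.

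The deformation of $\phi$ gives an isomorphism $P\cong X\times S^1$ and a path in $\mathcal S(P)$ from the Fubini–Study form to a form pulled back from $X$. As $b_1(X)=0$, we have $W=H^2(P;\mathbb R)$. So both hypotheses of Proposition 6.2 hold, and the central fiber has only ADE singularities. Brieskorn's theorem [Bri68] resolves them simultaneously after a further base change. ∎

### 6.3. Proof of Theorem A

**(1) implies (2).** Perform the base change, and let $\widetilde{\mathcal V}\to\mathcal V$ be the simultaneous resolution, with central fiber $\widetilde V$. Let $\Omega$ be the pullback of the ambient Kähler form.

There is a closed form $\beta$ on $\widetilde V$, supported near the exceptional curves, such that $\Omega+\beta$ is Kähler on $\widetilde V$. Extend $\beta$ to $\widetilde{\mathcal V}$ by a smooth trivialisation. Over a small disc, $\Omega+s\beta$ then tames every fiber for all $0<s\le1$. For these $s$, the Milnor fibration extends over the disc as a symplectic bundle, so its monodromy is symplectically isotopic to the identity. This proves (2), using an arbitrarily small deformation.

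**(2) implies (1).** After a base change, assume that $\psi$ is deformation trivial. This property is preserved by further base changes.

*Step 1: a global model.* By Looijenga [Loo86, Appendix], there is a flat projective family $\mathcal X\to\Delta$ with irreducible central fiber, smooth away from one point $p$, whose germ at $p$ is the given smoothing. After a base change, it has a semistable resolution that is an isomorphism away from $p$.

Run the minimal model program over $\mathcal X$. We obtain a morphism $\mathcal X'\to\mathcal X$, again an isomorphism away from $p$. Here $\mathcal X'$ is terminal, $X'_0$ is reduced, $(\mathcal X',X_0')$ is dlt, and $K_{\mathcal X'}$ is nef over $\mathcal X$.

Let $\mathcal L$ be relatively very ample on $\mathcal X$. By the bound on the length of extremal rays, $K_{\mathcal X'}+6\mathcal L$ is nef over $\Delta$. Choose a divisor in $|12\mathcal L|$ that misses $p$ and is transverse to $X_0$. Let $\mathcal Z'\to\mathcal Z$ be the double covers of $\mathcal X'\to\mathcal X$ branched along it.

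The canonical class of $\mathcal Z'$ is the pullback of $K_{\mathcal X'}+6\mathcal L$. So $\mathcal Z'$ is a semistable minimal model. The family $\mathcal Z$ is smooth except at two points, and near each of them it is a copy of the given smoothing.

*Step 2: the global monodromy.* Write the general fiber of $\mathcal Z$ as $Z=Q\cup M\cup M$, where $Q$ is the complement of the two Milnor fibers. Outside the Milnor balls, radial parallel transport for the Fubini–Study form identifies the family with $Q\times\Delta$.

We can make the form a product on $Q\times S^1$ by adding an exact form that vanishes on the fibers. This is the usual construction of the compactly supported monodromy. The monodromy of the resulting form is $\psi$ on each copy of $M$ and the identity on $Q$.

Apply the deformation of $\psi$ on both copies of $M$. This gives an isomorphism $P\cong Z\times S^1$ that is standard on $Q\times S^1$. It also gives a path in $\mathcal S(P)$, constant on $Q\times S^1$, which ends at a form pulled back from $Z$.

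*Step 3: cohomology classes.* The Milnor fiber is Stein, so $H^1(M,\partial M;\mathbb R)\cong H_3(M;\mathbb R)=0$. Hence $H^1(Z;\mathbb R)\to H^1(Q;\mathbb R)$ is injective. It follows that a class in $H^2(Z\times S^1;\mathbb R)$ lies in $W=H^2(Z;\mathbb R)$ if its restriction to $Q\times S^1$ is pulled back from $Q$.

This applies to the classes along our path. It also applies to classes coming from a resolution as in Proposition 6.2(1), because such a resolution contains $Q\times\Delta$. So both hypotheses of Proposition 6.2 hold for $\mathcal Z'$.

We conclude that the central fiber of $\mathcal Z'$, and hence $X_0'$, is irreducible with only ADE singularities. After another base change, Brieskorn's theorem resolves these simultaneously. Restricting to a neighbourhood of $p$ gives a simultaneous resolution of the smoothing. ∎

Corollaries 1.2 and 1.3 follow. For the first, note that if $\psi_s^k$ is symplectically isotopic to the identity, then $\psi^k$ is deformation trivial. For the second, a word that is trivial in $G$ acts as a product of squared Dehn–Seidel twists and their inverses.

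### 6.4. Proof of Corollary 1.5

All smooth surfaces of degree $d$ are symplectomorphic, so it suffices to treat one. Consider the family
$$w^{d-3}(x^3+y^3)+w^{d-4}z^4+F_d(x,y,z)+tw^d=0,$$
where $F_d$ is a general form of degree $d\geq5$. By Bertini's theorem, $X_0$ is singular only at $[0:0:0:1]$.

For the weights $(4,4,3)$, the terms of $F_d$ have weight greater than $12$. So the singularity is semi-quasi-homogeneous with principal part $x^3+y^3+z^4$. It has $p_g=1$. Its homological monodromy has order $12$ and does not have $1$ as an eigenvalue. The link is thus a rational homology sphere, and Mayer–Vietoris shows that $\phi^{12}$ acts trivially on the torsion-free cohomology of $X$.

A resolution of $X_0$ has $\chi(\mathcal O)=\chi(\mathcal O_X)-1\geq4$, so $X_0$ is not ruled. Exceptional divisors over a smooth threefold are ruled. So if the family could be filled in, its smooth central fiber would be birational to $X_0$. But that fiber has $\chi(\mathcal O)=\chi(\mathcal O_X)$, a contradiction.

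By Theorem B, no non-trivial power of $\phi^{12}$ is deformation trivial. ∎
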